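\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\tensor}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{The Quantum $F_4$, $E_6$, $E_7$, and $E_8$ Link Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that short lists of skein rules define the Reshetikhin-Turaev
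invariants of the smallest representations of $F_4$, $E_6$, $E_7$, and $E_8$
whenever $q$ is not a root of unity. The rules evaluate every link and
tangled graph, and they present the whole category of invariant tensors.
This extends Kuperberg's theorem for $G_2$ to all exceptional Lie algebras.
The same argument shows that the two-variable rules of the quantum
exceptional series are inconsistent, and hence that Deligne's conjectured
exceptional series of tensor categories does not exist.
\end{abstract}

There are two parts. The first states the rules and works out their
consequences on three strands. The second proves that the rules are complete,
by deleting one node at a time from the Dynkin diagram until only type $A$
is left.

\section{Rules for links and graphs}

Kuperberg \cite{K1} defined the quantum $G_2$ invariant by finitely many
local rules, and later showed that they imply all relations among diagrams
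with boundary \cite{K2}. Our goal is to do both things for the other four
exceptional Lie algebras $\g$.

Let $k$ be an algebraically closed field of characteristic zero. Let
$q\in k^\times$ not be a root of unity, and fix compatible roots of $q$.
Short roots have square length 2, and $[n]=(q^n-q^{-n})/(q-q^{-1})$.
A diagram is a tangled ribbon graph with boundary, read as a morphism. We
color its edges by the smallest nontrivial representation $V$ of $U_q(\g)$
and write $RT_\g$ for its value \cite{RT}. We write $c$ for the positive
crossing, $c_i$ for the crossing of strands $i$ and $i+1$, $m$ for a vertex
that merges two strands, and $m^*$ for one that splits a strand. We also set
$$U=\cup\circ\cap,\qquad I=m^*m,\qquad H=(1\tensor m)(m^*\tensor1).$$

Call a set of rules \emph{complete for $\g$} if, for every boundary, $RT_\g$
induces an isomorphism from the span of the diagrams modulo the rules to the
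space of invariant tensors. In particular, complete rules reduce every closed
diagram to a multiple of the empty one. So exactly one invariant satisfies
them and has $\br\emptyset=1$.

\begin{theorem}\label{thF4E8}
Consider the following rules for unoriented trivalent diagrams:
\begin{gather}
\bigcirc=d,\qquad m\,\cup=0,\qquad mm^*=1,\qquad
\cap\,c=\tau^2\,\cap,\qquad mc=\tau m,\label{r1}\\
c-c^{-1}=z(1-U)+z'(H-I),\label{r2}\\
(c-\mu)P=0,\quad\text{where }P=(c-\lambda)(c+1)(1-I-U/d).\label{r3}
\end{gather}
The coefficients are $\alpha=\lambda\mu$, $\tau=-\alpha^3$, and
\begin{align*}
d&=-(\alpha+\alpha^{-1})\left(1+
\frac{(1-\alpha^5)(1-\alpha^6)}{\alpha^5(1-\lambda)(1-\mu)}\right),\\
z&=-\frac{(1-\lambda)(1-\mu)(1-\alpha)}{1-\alpha+\alpha^2},\qquad
z'=\tau^2-\tau^{-2}+z(d-1).
\end{align*}
If $(\lambda,\mu)=(q^2,q^{-12})$, the rules are complete for $E_8$.
If $(\lambda,\mu)=(q^2,-q^{-6})$, they are complete for $F_4$ once we add
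\begin{equation}
P(m\tensor1)(1\tensor P)=0.\label{r4}
\end{equation}
\end{theorem}

\begin{theorem}\label{thE6}
The following rules for oriented diagrams, with trivalent sinks $m$ and
sources $m^*$, are complete for $E_6$. A circle is $[9][12]/[4]$, a positive
kink is $q^{52/3}$, and
\begin{gather*}
mm^*=1,\qquad mc=q^{-26/3}m,\\
(c-q^{4/3})(c+q^{-2/3})=(q^{-26/3}-q^{4/3})(q^{-26/3}+q^{-2/3})\,m^*m,\\
(x-q^{4/3})(x-q^{-32/3})(x-q^{-104/3})=0,
\end{gather*}
where $x$ is the positive full twist of two antiparallel strands.
\end{theorem}

\begin{theorem}\label{thE7}
The following rules for unoriented diagrams without vertices are complete for
$E_7$, with $V$ regarded as an odd vector space:
\begin{gather*}
\bigcirc=d=-\frac{[10][14][18]}{[5][9]},\qquad \cap\,c=q^{-57/2}\,\cap,\\
(c+q^{-21/2})P=0,\quad\text{where }P=(c+q^{3/2})(c-q^{-1/2})(1-U/d),\\
(x-q^{2})(x-q^{-12})(x-q^{-36})(P\tensor1)=0,\quad\text{where }x=c_2c_1^2c_2.
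\end{gather*}
\end{theorem}

\begin{theorem}\label{thseries}
If $\lambda$ and $\mu$ are independent indeterminates, then over
$\Q(\lambda,\mu)$ the rules (\ref{r1})--(\ref{r3}) imply that the empty
diagram is zero. Consequently the one-parameter tensor category conjectured
by Deligne \cite{D2} does not exist.
\end{theorem}

Most of these rules are not new, but their completeness is. Rules
(\ref{r1})--(\ref{r3}) are a form of the quantum exceptional relations of
Morrison, Snyder, and Thurston \cite{MST}. Savage and Westbury \cite{SW},
following \cite{Cv,GSZ}, gave rules for $F_4$ and showed that the diagrams
span the invariant tensors. They asked whether their functor is faithful, and
left open even whether closed diagrams can be evaluated. We answer both
questions in Section~\ref{seccompare}. Wenzl \cite{We} studied braid
generators for the invariant tensors in type $E$. Presentations are known for
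the classical groups \cite{CKM,BERT,BW,BER}, but as of September 2026 none
was available in types $E$ and $F$ \cite{SS}. The closest results to
Theorem~\ref{thseries} are computer calculations of Thurston and Westbury
\cite{Wy}, which rule out series for the first two rows of the magic square.
Deligne's conjecture concerns the fourth row.

The proof borrows several ideas. Adjoining a vector to a tensor category is a
device of Deligne \cite{D1}, and the algebra that we adjoin imitates a
quantized flag manifold \cite{HK}. Our projectors generalize those of Jones
and Wenzl and the clasps of \cite{K2}. The chain $248,56,27,16,10$ appears
geometrically in \cite{LM}, and the way we climb back up it resembles Majid's
double bosonization \cite{Ma}.

\subsection{The 1,0,1,1,5 Ansatz}

We first check that $RT_\g$ satisfies the rules. The relevant
decompositions are
\begin{align*}
248^{\tensor2}&=27000+30380+3875+248+1,\\
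26^{\tensor2}&=324+273+52+26+1, & 52\tensor26&=1053+273+26,\\
56^{\tensor2}&=1463+1539+133+1, & 133\tensor56&=6480+912+56,\\
27^{\tensor2}&=351'+351+27^*, & 27^*\tensor27&=650+78+1.
\end{align*}
On a summand $Z$ of $Y\tensor Y'$ the double braiding is
$q^{C(Z)-C(Y)-C(Y')}$, where $C$ is the Casimir number. If $Y=Y'$, the
braiding is its square root, with the sign that it has at $q=1$. With the
quantum Weyl dimension formula, this gives the rules for $E_6$ and $E_7$.
Rule (\ref{r4}) holds because $52$ does not occur in $52\tensor26$. The rest
comes from the next lemma, which is essentially in \cite{MST}.

\begin{lemma}\label{ansatz}
Let $V$ be an object of a ribbon category over a field, with a rotationally
invariant cap and vertex, nonzero dimension, and $mm^*=1$. Suppose that:
\begin{itemize}
\item the invariant spaces with $0,\ldots,4$ endpoints have dimensions
$1,0,1,1,5$;
\item $1,U,I,H,c$ are independent, and $c-c^{-1}$ is a combination of the
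first four;
\item $c$ has distinct eigenvalues $\lambda,-1,\mu$ on the common kernel of
$I$ and $U$, and none of $\lambda,\mu,\lambda\mu$ is a root of unity.
\end{itemize}
Then (\ref{r1})--(\ref{r3}) hold.
\end{lemma}

\begin{proof}
The rules hold for some $d,\tau,z,z'$; for (\ref{r2}), note that a quarter
rotation negates $c-c^{-1}$. Capping (\ref{r2}) gives the formula for $z'$.
On the eigenspace of $r\in\{\lambda,-1,\mu\}$, the operator $H$ is a scalar
$H_r$ with
\begin{equation}
z'H_r=r-r^{-1}-z.\label{Hr}
\end{equation}
A quarter rotation followed by multiplication by $c$ acts by
$$I\mapsto cH,\quad cH\mapsto\tau H,\quad H\mapsto\tau I,\qquad
1\mapsto\tau^2U,\quad U\mapsto c,\quad c\mapsto1.$$
These six diagrams satisfy a unique linear relation, which must be an
eigenvector of this action. So for some $\alpha$ and $\beta$ with
$\tau=-\alpha^3$, it reads
\begin{equation}
cH=\alpha H-\alpha^2I+\beta(c+\alpha^{-2}+\alpha^2U).\label{jacobi}
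\end{equation}
By (\ref{Hr}) we have an identity of polynomials in $r$,
$$(r-\alpha)(r^2-zr-1)-z'\beta r(r+\alpha^{-2})=(r-\lambda)(r+1)(r-\mu).$$
Its coefficients give $\alpha=\lambda\mu$, $z'\beta=-(1-\lambda)(1-\mu)-z$,
and the formula for $z$. Capping (\ref{jacobi}) and multiplying by $z'$ gives
a linear equation for $d$, whose solution is the stated one.
\end{proof}

For $F_4$ and $E_8$ the five diagrams are independent at $q=1$
\cite{GSZ,MST}. The coefficient of $c$ in $c^{-1}$ has square 1, by rotation,
and it is 1 at $q=1$. So the lemma applies for generic $q$, and the rules
specialize to every $q$ that is not a root of unity. In both cases
$$z'H_\lambda=\frac{(\lambda-1)(1+\lambda^3\mu^2)}{\lambda(1-\alpha+\alpha^2)}
\ne0,\qquad z'(H_\lambda-H_{-1})=\lambda-\lambda^{-1}\neq0.$$
Hence $z'$, $H_\lambda$, and $H_\lambda-H_{-1}$ are nonzero.

\subsection{Categorical preliminaries}

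Let $\cO$ be a local ring whose residue field is embedded in $k$. Except in
the proof of Theorem~\ref{thseries}, one may take $\cO=k$. A \emph{scalar} is
an element of $\cO$, or its product with an identity morphism, and a
\emph{unit} is an invertible scalar.

We consider an $\cO$-linear braided pivotal category $\cC$, closed under sums
and summands, which is generated by an object $X$, its dual, and some lines.
A \emph{line} is an invertible object whose dimension, self-braiding, and
double braidings with $X$ and with the other lines are scalars. We do not
assume that $\End(\one)$ consists of scalars, or that any morphism space is
finitely generated. The partial trace $\Tr$, the trace $\tr$, and the
dimension close strands on the left.

We assume that $\cC$ has a \emph{model}. This is a linear braided pivotal
functor to the finite-dimensional weight modules over $U_q$ of a reductive
Lie algebra, which sends $X$ to a simple module. We allow odd modules and a
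pivotal structure inherited from a larger algebra. A scalar is a unit if it
is nonzero in the model, and simple modules have nonzero dimension there.

Let $\cQ=\cO[c]\subset\End(X\tensor X)$. We assume that $c$ is diagonalizable
with scalar eigenvalues. Three of them are $1$, $-s$, and $e$, with
idempotents $P_0,P_1,P_2$ and images $Z_0,Z_1,Z_2$. In the model, $s=q^{-2}$
and $Z_0$ is the highest summand. The remaining idempotent is $P_-$, with
image $Z_-$. There are three types.
\begin{description}
\item[Type I.] $Z_-=0$.
\item[Type II.] $Z_-$ is a line $L$ whose double braiding with $X$ is $s^3$.
The projection and inclusion of $L$ are a cap and cup, meaning that they
satisfy the zigzag identities up to units.
\item[Type III.] $X=V\tensor\ell$, where $V$ satisfies (\ref{r1})--(\ref{r3}),
and $\ell$ is a line with self-braiding $s=\lambda^{-1}$ that braids trivially
with $V$. Here $e=\mu/\lambda$ and $Z_-=(X\tensor\ell)\oplus\ell^2$.
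\end{description}
In types II and III, $\cQ$ is closed under rotation, because it is spanned by
$1,U,c^{\pm1}$, together with $I$ and $H$ in type III. We impose three
conditions:
\begin{enumerate}
\item[(a)] No two eigenvalues of $c$ are equal or opposite in the model.
\item[(b)] $\Tr(u)$ is a scalar for all $u\in\cQ$. In particular, both twists
of $X$ are scalars.
\item[(c)] In types I and II, the double braiding $x=c_2c_1^2c_2$ on
$Z_2\tensor X$ satisfies a polynomial whose value at $-e$ is a unit.
\end{enumerate}
Only the following two chains of models will occur. Each algebra also has a
center, which we omit.
$$\begin{array}{cccccc}
\text{algebra}&X&\text{type}&e&c\text{ on }Z_-&\text{roots in (c)}\\ \hline
E_8&248&\text{III}&s^7&-s^{16},\ s^{31}&\\
E_7&56&\text{II}&s^6&-s^{15}&s^2,\ -s^8,\ s^9,\ s^{21}\\
E_6&27&\text{I}&s^5&&s^2,\ -s^7,\ s^8,\ s^{20}\\
D_5&16&\text{I}&s^4&&s^2,\ -s^6,\ s^7\\
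A_4&10&\text{I}&s^3&&s^2,\ -s^5,\ s^6\\ \hline
F_4&26&\text{III}&-s^4&s^7,\ s^{13}&\\
B_3&8&\text{II}&-s^3&s^6&s^2,\ s^5,\ -s^6,\ s^9\\
A_2&3&\text{I}&-s^2&&\text{(c) is not required}
\end{array}$$
Each set of rules in Theorems~\ref{thF4E8}--\ref{thE7} gives a category in
the corresponding row. We take the diagrams modulo the rules, and adjoin a
line $\ell$ that braids trivially with $V$ and whose self-braiding is inverse
to the eigenvalue of $c$ on the highest summand. Then we adjoin sums and
summands and put $X=V\tensor\ell$.

\begin{lemma}\label{odd}
Suppose that the braiding of an object $Y$ with itself is diagonalizable with
scalar eigenvalues satisfying (a).
\begin{enumerate}
\item If $\phi:Y\to Y'$ is invertible, then $\phi\tensor\phi^{-1}$ is a
combination of braids $Y\tensor Y'\to Y'\tensor Y$.
\item If $f\in\End(Y)$, then $f\tensor1=1\tensor f$. If also $\dim Y$ is a
unit, then $f=\tr(f)/\dim Y$.
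\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalues of $c^2$ differ by units, so the identity of $Y\tensor Y$ is
an odd polynomial in $c$. Slide $\phi$ or $f$ through each odd power.
\end{proof}

Our hypotheses are unchanged when diagrams are turned upside down, by a half
turn about a horizontal axis in the page. So every identity below has an
upside-down version, which we use freely.

\subsection{Calculations on three strands}

For $u\in\cQ$, let $u^{(i)}$ denote $u$ acting on strands $i$ and $i+1$. We
need the structure of the cubic Hecke algebra \cite{BM}. Impose on the group
algebra of the three-strand braid group a cubic relation with invertible
roots. Suppose that $r-r'$, $r^2-rr'+r'^2$, and $r^2+r'r''$ are units for each
ordering $r,r',r''$ of the roots. Then the quotient is a product of seven
matrix algebras, one for each nonempty set of roots. In the corresponding
representation these roots are the eigenvalues of $c_i$, each with
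multiplicity one, and the full twist $c_1^2x$ acts by $r^6$, $-(rr')^3$, or
$(rr'r'')^2$. The hypothesis holds for $1,-s,e$ in every row except $A_2$. We
apply this to the algebra generated by $c_1$ and $c_2$, modulo the ideal $J$
generated by $P_-^{(1)}$.

\begin{lemma}\label{five}
In type III, let $f$ consist of two parallel strands with a third edge
attached to one of them. Then $P_2fP_0=0$, where the idempotents act on the
parallel strands. The third edge may leave on either side, passing over or
under the other strand.
\end{lemma}

\begin{proof}
We work with $V$. Put $f=m\tensor1$ and
$$f_\pm=(1\tensor m)(c^{\pm1}\tensor1)=c^{\pm1}f(1\tensor c^{\mp1}).$$
This identity and $mc=\tau m$ show that all versions of $P_ifP_j$ differ by
units. Apply (\ref{r2}) to the crossing in $f_+-f_-$. The terms from $1$ and
$U$ join the parallel strands at a vertex, so the idempotents kill them. The
terms from $H$ and $I$ are $f(1\tensor H)$ and $Hf$. By (\ref{Hr}), $P_2fP_0$
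is therefore annihilated by the unit
\[\frac\mu\lambda-\frac\lambda\mu-z'(H_\lambda-H_\mu)
=\frac{(\mu-\lambda)(1+\lambda)(1+\mu)}{\lambda\mu}.\qedhere\]
\end{proof}

\begin{lemma}\label{six}
In every row except $A_2$, there is $u\in\cQ P_-$ such that
$$(x-s^2)P_2^{(1)}P_0^{(2)}=P_2^{(1)}c_2u^{(1)}P_0^{(2)}.$$
\end{lemma}

\begin{proof}
Consider types I and II. Modulo $J$, the element $P_2^{(1)}P_0^{(2)}$ survives
only in the representations $\{1,e\}$ and $\{1,-s,e\}$, where $x$ acts on it
by $-e$ and $s^2$. By (c), the left side lies in $P_2^{(1)}JP_0^{(2)}$. This
settles type I. In type II, a braid followed by a cap is a rotation of an
element of $\cQ$. Since $\cQ P_0=\cO P_0$, its product with $P_0^{(2)}$ is a
multiple of $(\cap\tensor1)P_0^{(2)}$. Likewise a cup followed by a braid and
$P_2^{(1)}$ is a multiple of $P_2^{(1)}(1\tensor\cup)$, hence of
$P_2^{(1)}c_2(\cup\tensor1)$. This settles type II.

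In type III we again work with $V$, and write $\equiv$ for equality modulo
terms like the right side. Lemma~\ref{five} gives
$P_2^{(1)}H^{(2)}P_0^{(1)}=0$. Expand $H$ by (\ref{r2}), multiply on the
right by $c_2c_1$, and use $P_0^{(1)}c_2c_1=c_2c_1P_0^{(2)}$. The identity
term vanishes because $P_2P_0=0$. The term from $u=I$ or $u=U$ is a multiple of
$$P_2^{(1)}u^{(2)}c_1c_2P_0^{(2)}=P_2^{(1)}c_1c_2u^{(1)}P_0^{(2)}\equiv0.$$
What remains is $P_2^{(1)}c_2^2c_1P_0^{(2)}\equiv\mu P_2^{(1)}P_0^{(2)}$.
Since $c_1^2x=c_1c_2^2c_1c_2^2$, we get
$(x-\lambda^2)P_2^{(1)}P_0^{(2)}\equiv0$. Passing from $V$ to $X$ multiplies
$x$ by $s^4$.
\end{proof}

\begin{lemma}\label{f4}
In the row $F_4$, rule (\ref{r4}) implies:
\begin{itemize}
\item[$(*)$] On $Z_2\tensor X$, the map $x-s^2$ factors through a sum of
copies of $Z_-\tensor X$.
\end{itemize}
\end{lemma}

\begin{proof}
The rule gives $P_2^{(1)}H^{(2)}P_2^{(1)}=0$. In a two-dimensional
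representation $\{r,r'\}$, the idempotent $\Pi$ of $r$ satisfies the Hecke
identity $\Pi^{(1)}\Pi^{(2)}\Pi^{(1)}=-rr'(r-r')^{-2}\Pi^{(1)}$. Here
$z=(1-s^4)/(s+s^2+s^3)$. By (\ref{Hr}), in the representations $\{e\}$,
$\{-s,e\}$, and $\{1,e\}$ the element $z'P_2^{(1)}H^{(2)}P_2^{(1)}$ equals
$P_2^{(1)}$ times
$$\frac{(1+s)(1-s^7)}{s^3(1+s+s^2)},\qquad-\frac{1+s^5}{s(1-s^3)},\qquad
\frac{(1-s^2)(1-s^5)}{(1-s^3)(1+s^4)}.$$
These are nonzero, so these three factors vanish modulo $J$. Hence
$(x-s^2)P_2^{(1)}\in J$.
\end{proof}

\section{Invariants of Levi subalgebras}

Suppose that $(\cC,X)$ belongs to a row that is not the last of its chain.
We will embed $\cC$ in a category that belongs to the next row. In the model,
this is restriction to the Levi subalgebra that preserves the highest weight
line.

\subsection{Adjoining a highest weight vector}

Let $\cD$ have the same objects as $\cC$, and put
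$$\cD(Y,Z)=\bigoplus_{i,j\ge0}
\cC(Y\tensor X^{\tensor i},Z\tensor X^{\tensor j})\big/\!\sim,$$
where $\sim$ makes all braids of the $i$ incoming strands, and all braids of
the $j$ outgoing strands, act trivially. If $f$ has $(i,j)$ such strands and
$g$ has $(i',j')$, their composite is
$$(g\tensor1)(1\tensor c_{X^{\tensor j},X^{\tensor i'}})(f\tensor1).$$
Tensoring on the left with $1_{Y'}$ is as in $\cC$. Tensoring on the right
sends $f$ to
$(1\tensor c_{X^{\tensor j},Y'})(f\tensor1)(1\tensor c_{Y',X^{\tensor i}})$.

Geometrically, the incoming strands start on a wall behind the page, and the
outgoing strands end on a wall in front of it. Their ends may slide along the
walls, which is exactly the relation $\sim$. Both products are juxtaposition,
so $\cD$ is a monoidal category.

The identity of $X$ gives morphisms $v:\one\to X$ and $v^*:X\to\one$ in $\cD$.
Strands pass over $v$ and under $v^*$:
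$$c(1\tensor v)=v\tensor1,\qquad(1\tensor v^*)c=v^*\tensor1,\qquad
c(v\tensor v)=v\tensor v.$$
Put $t=v^*v$, $t_l=t\tensor1$, and $t_r=1\tensor t$. The last two commute with
all morphisms. Put $\iota=1\tensor v:X\to X\tensor X$, and put
$\br u=(1\tensor v^*)u\iota$ for $u\in\cQ$. Then $\br1=t_r$, $\br c=vv^*$, and
$\br{c^2}=t_l$. Hence
\begin{equation}
t_l-st_r=(1-s)vv^*+\br{(c-1)(c+s)}.\label{hecke}
\end{equation}
Lemma~\ref{six} becomes
\begin{equation}
P_2\iota\,(t_l-s^2t_r)=P_2\iota\,\br u\quad\text{for some }u\in\cQ P_-.
\label{sixD}
\end{equation}

In types II and III let $\epsilon=\cap\,\iota$, and in type III let
$a=m\iota$. Their upside-down versions are $\epsilon^*$ and $a^*$. Then
$\br{\cQ P_-}$ is spanned by $\epsilon^*\epsilon$ and $a^*a$. We omit tensor
factors that are lines when no confusion can result. The following identities
hold in the types where they make sense:
\begin{equation}\label{small}
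\begin{gathered}
\br uv\in\cO\,tv,\qquad \epsilon\br u\in\cO\,t\epsilon,\qquad
av=0,\qquad\epsilon a=0,\qquad a^2\in\cO\,v\epsilon,\\
aa^*\in\br\cQ,\qquad aa^*v\in\cO^\times tv,\qquad
P_2\iota a=0,\qquad P_2\iota a^*v=0.
\end{gathered}
\end{equation}
Indeed, each diagram in the first line is a vertex, or a rotated element of
$\cQ$, applied to $v\tensor v$. Next, $aa^*$ is a unit times $\br{cH}$, and
$H_\lambda$ is a unit. The last two identities are Lemma~\ref{five}.

Define morphisms $g_0,g_1,\ldots$ out of $X$, with degrees $d_0,d_1,\ldots$,
as follows:
$$\begin{array}{lll}
\text{I:}&1,\ P_1\iota,\ P_2\iota&\text{of degrees }0,1,2;\\
\text{II:}&1,\ P_1\iota,\ P_2\iota,\ \epsilon&\text{of degrees }0,1,2,3;\\
\text{III:}&1,\ P_1\iota,\ P_2\iota,\ a,\ P_1\iota a,\ \epsilon&
\text{of degrees }0,1,2,2,3,4.
\end{array}$$
None of them involves $v^*$. Let $\cS_i$ consist of the sums of morphisms
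$wg_j$ with $j\ge i$ and $w$ in $\cD$. It is zero past the end of the list.

\begin{lemma}\label{flag}
We have $g_i(t_l-s^{d_i}t_r)\in\cS_{i+1}$. In particular,
$\prod_i(t_l-s^{d_i}t_r)=0$ on $X$.
\end{lemma}

\begin{proof}
For $g_0$ use $t_l-t_r=\br{c^2-1}$. For $g_1$ use (\ref{hecke}) and $g_1v=0$.
For $g_2$ use (\ref{sixD}). The target of $\epsilon$ is a line on which
$t_l=s^3t_r$ or $t_l=s^4t_r$, according to the type. The target of $a$ is
$X\tensor\ell$, and $t_l=s^2t_r$ on $\ell$. So the cases $g_0$ and $g_1$ give
$g_3(t_l-s^2t_r)\in\cS_1a$ and $g_4(t_l-s^3t_r)\in\cS_2a$. By (\ref{small}),
$\cS_1a\subset\cS_4$ and $\cS_2a\subset\cS_5$.
\end{proof}

\subsection{Constructing the projectors}

We must show that nothing is lost in passing to $\cD$. Let $x_n$ be the double
braiding of $X$ with $X^{\tensor n}$. If $w\in\cD(X,Y)$ has $n$ incoming
strands, let $T(w)$ be the class of $w\circ x_n$. Up to a braid of the incoming
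strands, $x_{n+j}$ is $x_n$ followed by the double braiding of the first $n+1$
strands with the last $j$. So if $g$ involves no $v^*$ and $g'$ involves no
$v$, then
\begin{equation}
T(t_r^jg'g)=t_l^jg'T(g).\label{T}
\end{equation}
We have $T(u\iota)=uc^2\iota$. If $T(a)=\kappa a$, the same description of
$x_2$ gives $T(u\iota a)=s^2\kappa\,uc^2\iota a$. Thus each $g_i$ with $i\ge1$
is an eigenvector of $T$. In the model its eigenvalue is a positive power
of $s$.

\begin{lemma}\label{closure}
Let $\cE$ be the $\cO[t_r]$-span of $1$, $\br\cQ$, and, in type III,
$a^*\br\cQ a$. Then $\cE$ is stable under $t_l$ and $T$, and its elements have
traces in $\cO[t]$.
\end{lemma}

\begin{proof}
The space $\br\cQ$ is spanned by $t_r$, $vv^*$, $\epsilon^*\epsilon$, and
$a^*a$, together with either $\br{P_2}$ or $t_l$. Multiplication by $t_l$
clearly takes $1$ and the first four into $\cE$. By (\ref{sixD}),
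$t_l\br{P_2}$ is a combination of $t_r\br{P_2}$, $\br{P_2}\epsilon^*\epsilon$,
and $\br{P_2}a^*a$. The second lies in $\cE$ by (\ref{small}). So does the
third, after we expand $\br{P_2}$ in the other spanning set. Finally
$t_la^*\br ua=a^*(t_l\br u)a$. This lies in $\cE$ because
$(a^*)^2\br\cQ a^2\subset\cO\,t_r^2\epsilon^*\epsilon$. Stability under $T$
now follows from (\ref{T}).

The trace of $\br u$ is in $\cO t$ by (b). In the trace of $a^*\br ua$, the two
vertices form a tree with four legs, which meets $u$ along two adjacent
edges. The result is a rotated element of $\cQ$ placed between $v\tensor v$
and $v^*\tensor v^*$, so it lies in $\cO t^2$.
\end{proof}

\begin{lemma}\label{clasp}
For each $n$ there is $p_n\in\End_\cC(X^{\tensor n})$ with
$c_ip_n=p_nc_i=p_n$ for all $i$. It is a combination of braids whose
coefficients sum to 1, and $\tr(p_n)$ is a unit.
\end{lemma}

\begin{proof}
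Take $p_1=1$, and suppose that $p_1,\ldots,p_n$ exist. Note that $p_n$ absorbs
any $p_j$ placed on some of its strands. If $g_i$ has $n-j$ incoming strands
with $j\ge0$, let $G_i=(g_i\tensor1)(1\tensor p_n)$, a morphism of $\cC$. For
$i\ge1$, (\ref{T}) and Lemma~\ref{flag} give
$$T(t_r^jg_i)-\xi_it_r^jg_i\in\cS_{i+1},$$
where $\xi_i$ is a scalar that is a positive power of $s$ in the model. Place
$p_n$ on the incoming strands and $p_j$ on the outgoing strands. This turns an
identity in $\cD$ into one in $\cC$. It says that $G_i(x_n-\xi_i)$ is a sum of
morphisms that factor through the $G_{i'}$ with $i'>i$. Therefore
$$p_{n+1}=(1\tensor p_n)\prod_{i\ge1}\frac{x_n-\xi_i}{1-\xi_i}$$
is killed by every $G_i$ with $i\ge1$, and hence by $c_1-1$. The upside-down
argument gives $p_{n+1}c_1=p_{n+1}$. The other $c_i$ are absorbed because
$x_n$ commutes with $1\tensor p_n$.

The class of $p_{n+1}$ in $\cD(X,X)$ is a polynomial in $T$ applied to
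$t_r^n$. By Lemma~\ref{closure}, its trace is a scalar times $t^n$. So
$\Tr(p_{n+1})$ is a scalar times $p_n$, and $\tr(p_{n+1})$ is a scalar. In the
model, $p_{n+1}$ is an idempotent that fixes the highest weight vector, and
the full twist is 1 on its image. The other summands have smaller Casimir
numbers, so the image is the highest summand. Its dimension is nonzero.
\end{proof}

Now invert $t_r$ in $\cD$, and adjoin summands. By Lemma~\ref{flag}, $t_l$ and
$t_r$ each divide a power of the other on $X$. The same then holds on $X^*$,
and it is clear on lines. So $t$ becomes invertible in every region of a
diagram, and $\cD$ remains monoidal.

\begin{lemma}\label{faithful}
The functor $\cC\to\cD$ is faithful.
\end{lemma}

\begin{proof}
If $t_r^nf=0$ before localization, then $f\tensor p_n=0$ in $\cC$. Braid $p_n$
to the left and take its trace.
\end{proof}

\subsection{Deleting a node}

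The operator $K=t_lt_r^{-1}$ commutes with all morphisms, and
$K_{Y\tensor Z}=K_Y\tensor K_Z$. By Lemma~\ref{flag}, each object splits as
$Y=\bigoplus Y_i$. Here $Y_i$, the part of \emph{degree} $i$, belongs to the
generalized eigenvalues of $K$ that equal $s^i$ in the model. By
Lemma~\ref{closure}, each $\dim X_i$ is a scalar.

Lemma~\ref{flag} also shows that $g_i$ kills $X_{<d_i}$, and that the
projection onto $X_{\ge n}$ is a sum of morphisms $wg_i$ with $d_i\ge n$.
A strand can pass over each $g_i$. Therefore $c_{Y,X}$ and its inverse never
raise the degree of the lower strand $X$. This property passes to duals,
products, and summands.

Let $b$ be the part of $c$ that preserves the degree of each strand. By this
triangularity, $b$ is invertible and satisfies the hexagon identities. Let
$\cL$ be the monoidal subcategory of $\cD$ generated by $\cC$ and $K$, with
summands adjoined. Then $\cL$ is pivotal, and $b$ is a braiding on it.

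To get a model of $\cL$, evaluate $v$ and $v^*$ as a highest weight vector of
$X$ and its dual. This respects composition and tensoring on the left. It
sends $t_r$ to 1, and it sends $K$ to $q^{2(\omega,\,\cdot\,)}$, where $\omega$
is the highest weight. Since $K_Y\tensor1=K_{Y\tensor Z}(1\tensor K_Z^{-1})$,
it is monoidal on $\cL$. It sends $b$ to the braiding of the Levi subalgebra.

\begin{lemma}\label{descent}
Let $N=X_1$. Then $(\cL,N)$ belongs to the next row, with the same $s$ and
with $e'=e/s$ in place of $e$. We have $X_2=W$ in types I and II, and
$X_2=W\oplus\ell$ in type III, where
$$Z_2(N)\cong X_0\tensor W\cong(Z_2)_2.$$
Let $R$ be $0$, $L$, or $N\tensor\ell$ according to the type. If $X$ satisfies
$(*)$, then the map $x-s^2$ for $N$ factors through a sum of copies of
$X_0\tensor R$.
\end{lemma}

\begin{proof}
We examine $X\tensor X$ one degree at a time. We write morphisms into an
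object as if they were elements of it.

\emph{Degrees 0 and 1.} By (\ref{hecke}), the projection onto $X_0$ is
$t_r^{-1}vv^*$. Thus $v$ identifies $X_0$ with $\one$ in $\cD$. For $y$ in any
object we have $b(y\tensor v)=v\tensor y$ and $b(v\tensor y)=Ky\tensor v$. So
$X_0$ is a line of $\cL$, with double braiding $K$. Degrees 0 and 1 of
$X\tensor X$ are spanned by $\iota X_0$, $\iota N$, and $c\iota N$, all of
which $P_2$ and $P_-$ kill. Hence for $n$ in $N$,
\begin{equation}
c(v\tensor n)=s\,n\tensor v+(1-s)\,v\tensor n.\label{deg1}
\end{equation}

For $Y$ in $\cC$, let $E:X_0\tensor Y\to Y\tensor N$ be the corresponding block
of $c_{X,Y}$, and let $F:Y\tensor N\to X_0\tensor Y$ be the block of $c_{Y,X}$.
We omit the factor $X_0$, so that $E$ lowers the degree in $Y$ by one and $F$
raises it. Both commute with the morphisms of $\cC$. Write $\doteq$ for an
identity in which each term may be multiplied by a unit depending on the
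degrees. Then
\begin{gather}
E_{Y\tensor Z}\doteq1\tensor E+(1\tensor b)(E\tensor1),\qquad
F_{Y\tensor Z}\doteq1\tensor F+(F\tensor1)(1\tensor b),\label{leibniz}\\
EF\doteq1+b^2+(F\tensor1)(1\tensor b)(E\tensor1).\label{EF}
\end{gather}
The first line is the hexagon identity. The second is the block
$Y\tensor N\to X_0\tensor Y\tensor N$ of
$E_{X\tensor Y}\,c=(c\tensor1)E_{Y\tensor X}$, computed with (\ref{deg1}).

\emph{The extra line in type III.} Put $h=a^*v$. By (\ref{small}), $ah$ is a
unit times $tv$. So $X_2=W\oplus\ell$, where $W$ is the kernel of $a$ and
$\ell$ is the image of $h$. On $W$, the map $g_2$ is split injective and
$\br{\cQ P_-}$ vanishes. So $K=s^2$ on $W$ by (\ref{sixD}).

Let $\gamma:N\tensor N\to X_0\tensor\ell$ be the block of $m$, and let
$\gamma^*$ be the block of $m^*$. Their two zigzags are the off-diagonal blocks
of $H$ in degree 1. In that degree $H$ is a scalar plus a unit times $c$,
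because $H_\lambda-H_{-1}$ is a unit. So $\gamma$ and $\gamma^*$ are a cap and
cup for $N$. The rule $mm^*=1$ and the value of $ah$ show that
$\gamma\gamma^*$ is a scalar, and the model shows that it is a unit.

Now $m^*v$ is $\gamma^*$ plus a combination of $h\tensor v$ and $v\tensor h$,
and it is an eigenvector of $c$. Since $P_2\iota h=0$, the vector
$(c-1)(c+s)(h\tensor v)$ is a unit times $t\,m^*v$. It follows that $c$
preserves the span of $h\tensor v$, $\gamma^*$, and $v\tensor h$, that $Eh$ is
a unit times $t\gamma^*$, and that $b$ acts on $\gamma^*$ by a scalar. By the
upside-down argument, $c$ also preserves the complement
$$(W\tensor v)\oplus\ker\gamma\oplus(v\tensor W),$$
on which $P_-=0$. In types I and II we put $\gamma=0$ and $W=X_2$, so that
this sum is all of degree 2.

\emph{Degree 2.} For $w$ in $W$ and $n$ in $\ker\gamma$, triangularity gives
\begin{gather*}
c(w\tensor v)=v\tensor w,\qquad cn=bn+v\tensor Fn,\\
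c(v\tensor w)=s^2w\tensor v+Ew+v\tensor Dw
\end{gather*}
for some $D$. On this summand $c$ satisfies
$$\chi(c)=(c-1)(c+s)(c-e)=c^3-\sigma_1c^2+\sigma_2c-\sigma_3=0.$$
The three components of $\chi(c)(w\tensor v)=0$, and the component of
$\chi(c)n=0$ in $W\tensor v$, give in turn
$$D=\sigma_1-e',\qquad bE=e'E,\qquad FE=(1-s)(1-e')(e'+s),\qquad Fb=e'F.$$
So $FE$ is a unit, and $\ker\gamma=EW\oplus\ker F$. On $\ker F$ we have $c=b$.
The eigenvalue $e$ does not occur there. Indeed, $E$ kills $(Z_2)_2$ because
$(Z_2)_1=0$, whereas $E$ is injective on $N\tensor N$ by (\ref{deg1}) and
(\ref{leibniz}).

Thus $b$ has eigenvalues $1,-s,e'$ on $\ker\gamma$, and
$Z_2(N)\cong X_0\tensor W$. On the three copies of $W$, $c$ acts by a cyclic
scalar matrix annihilated by $\chi$. Hence $(Z_2)_2\cong X_0\tensor W$. If $X$
has type III, then $N$ has type II with line $X_0\tensor\ell$, whose double
braiding with $N$ is $s\cdot s^2$. Otherwise $N$ has type I. The pieces $X_3$
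and $X_4$ are dual to $N$ or $X_0$ up to lines, so $N$, $N^*$, and lines
generate $\cL$. Condition (a) is read from the model.

\emph{Traces.} Restricting $\Tr(c)$ to $N$ gives
$\Tr(c)=\Tr(b)+(1-s)\dim X_0$, so $\Tr(b)$ is a scalar. The images of the
idempotents $P_2$ and $P_-$ of $N$ have scalar dimensions. By
Lemma~\ref{odd}, these idempotents have scalar partial traces. Together with
$1$ and $b$ they span $\cO[b]$, which proves (b).

\emph{Degree 3.} Let $\cI$ consist of the morphisms of $\cL$ that factor
through a sum of copies of $R$. Modulo $\cI$, the objects $(Z_-)_3$,
$X_3\tensor X_0$, and (in type III) $\ell\tensor N$ vanish. What remains of
degree 3 is $(W\tensor N)\oplus(N\tensor W)$, and $\chi(c)=0$ there. If we
identify the two summands by $b$, then
\begin{equation}
c=\begin{pmatrix}0&\beta\\1&\delta\end{pmatrix},\label{deg3}
\end{equation}
where $\beta$ is the double braiding $b^2$ on $W\tensor N$. The first column
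of $\chi(c)=0$ gives $\delta=\sigma_1+\sigma_3\beta^{-1}$, and then
\begin{equation}
(\beta-s)(\beta+e)(\beta-se)\in\cI.\label{beta}
\end{equation}
The twists of $W$, $N$, and $R$ are scalars, so $\beta$ acts by one fixed
scalar on all morphisms from $R$. The operator $x$ for $N$ is $s\beta$. It
therefore satisfies a polynomial with roots $s^2$, $-se$, $s^2e$, and one more
root if $R\ne0$. The model gives the last root as listed in the table. This
proves (c).

Finally, assume $(*)$. The diagonal block of $x-s^2$ on $(Z_2)_3\tensor X_0$
is $s^3-s^2$, and $(Z_-\tensor X)_3$ is a sum of copies of $R\tensor X_0$. So
$(Z_2)_3$ vanishes modulo $\cI$. Then (\ref{deg3}) satisfies $(c-1)(c+s)=0$,
which gives $\beta-s\in\cI$.
\end{proof}

\subsection{The ends of the two chains}

When $\cO=k$, call $(\cC,X)$ \emph{standard} if the model functor is full, and
if every relation among oriented $X$-colored tangles that holds in the model
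also holds in $\cC$. Strands colored by lines can be pulled off any tangle at
the cost of units, so they do not affect the second condition.

We use quantum Schur-Weyl duality \cite{Ji}. The Hecke algebra maps onto the
intertwiners of each tensor power of the vector representation of
$U_q(\mathfrak{gl}_n)$, and the kernel is generated by the antisymmetrizer on
$n+1$ strands. Suppose that an object $M$ has the vector representation as its
model, has scalar twists, and satisfies the Hecke relation. That relation
evaluates circles and reduces all $M$-colored tangles to bent braids. So if
$\Lambda^{n+1}M=0$, these tangles satisfy all relations of the model.

\begin{lemma}\label{endE}
Start in the row $E_8$, $E_7$, or $E_6$ with our rules, and apply
Lemma~\ref{descent} until the row $A_4$ is reached. There the eigenvalue $e'$
satisfies $e'=s^3$ in $\End(\one)$. If $\cO=k$, the resulting pair is standard.
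\end{lemma}

\begin{proof}
In the row $E_6$ we have $Z_2\cong X^*\tensor L$ for some line $L$. Either
this is one of the rules, or it follows from $X_2\cong N^*\tensor(\text{line})$
in the row $E_7$. By the model, $L$ has degree 4. Hence
$X_0\tensor W\cong(Z_2)_2\cong W^*\tensor L$. So in the row $D_5$ we have
$Z_2\cong Z_2^*\tensor L'$, and the model shows that $L'$ has degree 5.

Let $X$ now belong to the row $D_5$. Since $Z_2$ vanishes below degree 2, it
also vanishes above degree 3, and $(Z_2)_3\cong W^*\tensor(\text{line})$.
Degree 4 of $X\tensor X$ is $W\tensor W$, and $c=b$ there. So $W$ and $M=W^*$
satisfy the Hecke relation $(b-1)(b+s)=0$.

By (\ref{deg3}) and (\ref{beta}), $(Z_2)_3$ is isomorphic to the summand of
$W\tensor N$ on which $\beta$ is $-e$ or $se$. By Lemma~\ref{odd}, the partial
trace of the projection onto this summand is $\dim(Z_2)_3/\dim N$, a unit.
Hence $N$ is a summand of
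$$W^*\tensor(Z_2)_3\cong M\tensor M\tensor L''$$
for a line $L''$. The twist of $N$ differs by a unit from that of
$S^2M\tensor L''$, so
$$\Lambda^2M\tensor L''\cong N\oplus N'.$$
In the Hecke algebra, the braiding of $\Lambda^2M$ with itself has eigenvalues
in the ratio $1:-s:s^3$. The eigenspaces $Z_0(N)$ and $Z_2(N)$ have unit
dimension, so comparing eigenvalues and taking traces gives $e'=s^3$. Applying
Lemma~\ref{odd} to the projection onto $N$ gives $N\tensor N'=0$. Hence $N'=0$.

Up to a line, $\Lambda^6M$ is now a summand of $N^{\tensor3}$ on which both
crossings act by $s^3$. So $x=s^{12}$ on it. But the eigenvalues of $x$ are
$s^2$, $-s^5$, and $s^6$, and therefore $\Lambda^6M=0$. Thus tangles colored
by $M$, and hence by $N$, satisfy all relations of the model.

For fullness, note that $X_0\tensor W\cong Z_2(N)$ identifies $M^*$ with
$\Lambda^4M$ up to a line. This supplies the determinant of $M$ and its dual.
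Every line that we have used is a product of powers of $\ell$ and the
successive lines $X_0$, and their weights are linearly independent. So two
such lines are isomorphic if their models are. By Schur-Weyl duality, tangles
and determinants give all intertwiners.
\end{proof}

\begin{lemma}\label{endF}
Start with the rules for $F_4$ and apply Lemma~\ref{descent} twice. The
resulting pair $(\cL,N)$ in the row $A_2$ is standard.
\end{lemma}

\begin{proof}
By Lemmas~\ref{f4} and \ref{descent}, $(*)$ holds in the row $B_3$. In the
second step, $W\cong N^*\tensor L$, and $\beta-s$ factors through copies of
$L$. By Lemma~\ref{odd}, all endomorphisms of $N$ come from $\End(\one)$. So
$\beta-s$ is an element of $\End(\one)$ times a cap followed by a cup.

Rotating this relation gives $b-\nu b^{-1}=\rho$ on $N\tensor N$, with $\nu$ a
scalar and $\rho\in\End(\one)$. Taking the trace over $Z_2(N)$ shows that
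$\rho$ is a scalar too. So $N$ satisfies the Hecke relation of its model,
$(b-1)(b+s^2)=0$, and $\Lambda^2N=Z_2(N)$.

On $\Lambda^2N\tensor N$, the projection onto $\Lambda^3N$ is a multiple of
$x-s^2$. So $\Lambda^3N$ is a summand of a line, and its double braiding with
$N$ is a scalar. In the Hecke algebra this double braiding has different
values on the summands of shapes $(2,1,1)$ and $(1,1,1,1)$. The first occurs
in the model, so $\Lambda^4N=0$. Since $\Lambda^2N\cong N^*$ up to a line, we
finish as in Lemma~\ref{endE}.
\end{proof}

\subsection{Comparison with $RT_\g$\label{seccompare}}

\begin{lemma}\label{ascent}
In Lemma~\ref{descent}, if $(\cL,N)$ is standard, then so is $(\cC,X)$.
\end{lemma}

\begin{proof}
We again omit factors of $X_0$. We have maps $E^i:X_i\to N^{\tensor i}$ and
$F^i:N^{\tensor i}\to X_i$. We claim that
\begin{equation}
1_{X_i}=F^iB_iE^i\label{split}
\end{equation}
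for some combination $B_i$ of $N$-colored braids. For $i\le1$ this is
(\ref{deg1}). For $i=2$ it holds because $FE$ is a unit on each of $W$ and
$\ell$, and $E$ maps them to distinct eigenspaces of $b$.

For $i\geq3$, let $n$ be the top degree of $X$. The maps $E$ and $F$ commute
with the cap and cup, and they vanish on lines of $\cC$. So by
(\ref{leibniz}), the maps between $X_i$ and $X_{i-1}$ are, up to units and
crossings, transposes of those between $X_{n+1-i}$ and $X_{n-i}$. For $i=n$
this makes $FE$ a unit times an $N$-colored circle. For $i=3$ in type III, it
makes $F(\pi\tensor1)E$ a unit times a zigzag of $\gamma$ and $\gamma^*$,
where $\pi$ projects $X_2$ onto $\ell$. Both are units, and $\pi$ has the form
$F^2BE^2$. This proves (\ref{split}).

Next we claim that each map
\begin{equation}
(E^{i'}\tensor E^{j'})\,c\,(F^i\tensor F^j)\label{block}
\end{equation}
is a combination of $N$-colored braids. By (\ref{leibniz}), we can trade
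$1\tensor F$ for $F_{X\tensor X}$ and $F\tensor1$. By induction on $j$, the
map $F^i\tensor F^j$ is therefore a combination of maps of the following form:
a braid, then some $F^r\tensor v$, then a power of $F_{X\tensor X}$. The
crossing $c$ commutes with $F_{X\tensor X}$ and sends $F^r\tensor v$ to
$v\tensor F^r$. Expand the result by (\ref{leibniz}), and use (\ref{EF}) to
move each $E$ past the $F$'s until it kills $X_0$. Only braids remain. The
same argument applies to powers of $c$, and so to $c^{-1}$.

Let $f$ be a combination of $X$-colored tangles that vanishes in the model.
Insert (\ref{split}) on every edge, and attach maps $F^i$ and $E^i$ at the
endpoints. By (\ref{block}), the result is a combination of $N$-colored
tangles. It vanishes in the model, so it vanishes. By (\ref{split}), $f=0$ in
$\cL$. By Lemma~\ref{faithful}, $f=0$ in $\cC$.

For fullness, let $\phi:Y\to Z$ be an intertwiner in the model. It is also an
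intertwiner for the Levi subalgebra, so it comes from $\cL$. Thus it is the
matrix coefficient at $v^{\tensor n}$ of some
$f\in\cC(Y\tensor X^{\tensor n},Z\tensor X^{\tensor n})$. If $S$ is simple, an
intertwiner $Y\tensor S\to Z\tensor S$ is determined by its coefficient at the
highest weight vector of $S$. This is because a nonzero singular vector in
$Y^*\tensor Z\tensor S$ has a nonzero component along that vector. Hence
$(1\tensor p_n)f(1\tensor p_n)$ maps to $\phi\tensor p_n$. Tracing out $p_n$
shows that $\phi$ comes from $\cC$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thF4E8}, \ref{thE6}, and \ref{thE7}]
By Lemmas~\ref{endE}, \ref{endF}, and \ref{ascent}, the category defined by
each set of rules is standard. So the diagrams span the invariant tensors, and
the rules imply all relations among oriented tangles. It remains to reduce a
general relation to one of this kind.

Since $mm^*=1$, attaching vertices at the endpoints loses no information. So we
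may assume that each diagram has an even number of vertices, and for $E_6$
that it has as many sources as sinks. The vertex $m$ is an isomorphism from an
eigenspace of $c$ to $V$ or $V^*$, with inverse $m^*$. Bring the vertices
together in pairs by an isotopy. Lemma~\ref{odd} replaces each pair by a
combination of tangles.

In the unoriented cases, orient half of the endpoints inward and half outward.
Each tangle is then an oriented tangle with equally many copies of the
isomorphism $V\to V^*$ and of its inverse. Lemma~\ref{odd} removes these in
pairs as well.
\end{proof}

The relations of Savage and Westbury \cite{SW} imply our rules for $F_4$ over
$\Q(q)$, so their functor is faithful. Up to normalization, their relations
include (\ref{r1}), (\ref{r2}), and a formula for $cH$. These make the span of
$1,U,I,H,c$ stable under $c$, which gives (\ref{r3}). For (\ref{r4}), place
$P_2$ on two pairs of adjacent endpoints in their pentagon relation. Every
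term becomes a multiple of $P_2(m\tensor1)(1\tensor P_2)$, so we need only
check that the total coefficient is nonzero. At $q=1$ the relation is the one
in \cite{GSZ}. If the bigon is normalized to 28, then $H=14$ on $Z_2$. The
pentagon, the trees, the planar forests, and the forests with a crossing then
contribute $196+112+7+9\ne0$.

\begin{proof}[Proof of Theorem~\ref{thseries}]
Let $\cO$ be the localization of $\Q(\lambda)[\mu]$ at $\mu=\lambda^{-6}$, and
embed its residue field in $k$ by $\lambda=q^2$, with $q$ transcendental. Over
$\cO$, the rules (\ref{r1})--(\ref{r3}) define a category in the row $E_8$.
After four applications of Lemma~\ref{descent}, the eigenvalue $e=\mu/\lambda$
has become $\mu\lambda^3$. By Lemmas~\ref{endE} and \ref{faithful}, the scalar
$\mu\lambda^3-\lambda^{-3}$ annihilates the empty diagram. This scalar is
invertible in $\Q(\lambda,\mu)$, which proves the first claim.

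Deligne's conjecture \cite{D2} calls for a rigid symmetric category over a
field of rational functions, containing a Lie algebra $V$ with nondegenerate
Killing form. Its invariant spaces have dimensions $1,0,1,1,5$. Besides $\one$
and $V$, the square $V\tensor V$ has one antisymmetric and two symmetric
summands. The Casimir tensor $\Omega$, a multiple of $H$, acts on these by $0$,
$\xi$, and $\eta$, where $\xi/\eta$ is not constant.

Given such a category, a Drinfeld associator deforms it to a ribbon category
over power series in $\hbar$, in which $c$ is the flip times
$\exp(\hbar\Omega/2)$ \cite{Ca}. The morphism spaces are the old ones with
power series coefficients. Invert $\hbar$ and normalize the vertex. Reducing
modulo $\hbar$, as we did after Lemma~\ref{ansatz}, shows that the lemma
applies with $\lambda=\exp(\hbar\xi/2)$ and $\mu=\exp(\hbar\eta/2)$. These are
algebraically independent because $\xi/\eta\notin\Q$. This contradicts the
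first claim.
\end{proof}

\subsection{Open questions}

Our rules evaluate every diagram, but the proof makes a diagram much larger
before simplifying it. So it answers only part of the last question of
\cite{K1}, which asks for a definition based on Euler characteristic.

\begin{question}
Is there an evaluation algorithm in types $E$ and $F$ that steadily reduces
some geometric complexity? Does it lead to a basis of diagrams?
\end{question}

Lemma~\ref{clasp} divides by quantum integers of unbounded size, so we have
proved nothing at roots of unity.

\begin{question}
At which roots of unity do the same rules describe the tilting modules?
\end{question}

By Theorem~\ref{thseries}, the pairs $(\lambda,\mu)$ for which
(\ref{r1})--(\ref{r3}) are consistent lie on finitely many curves.

\begin{question}
Which pairs are they, and are they all among the examples of \cite{MST}?
\end{question}

\end{document}
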